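\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{mythm}{Theorem}
\newtheorem{mycor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\Diff{\operatorname{Diff}}
\newcommand\Rot{\operatorname{Rot}}
\newcommand\dist{\operatorname{dist}}
\newcommand\eps{\epsilon}
\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\fl[1]{\lfloor #1\rfloor}
\newcommand\ce[1]{\lceil #1\rceil}

\begin{document}

\title[Smooth maps with strictly convex rotation sets]{$C^\infty$ torus diffeomorphisms with\\ strictly convex rotation sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $C^\infty$ diffeomorphisms of the two-torus, arbitrarily close to the identity, whose rotation set is strictly convex and hence has uncountably many extreme points.\\
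$ $\\
{\sc R\'esum\'e.} Il existe des diff\'eomorphismes $C^\infty$ du tore, arbitrairement proches de l'identit\'e, dont l'ensemble de rotation est strictement convexe.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rotation sets and smoothness}
Let $f$ be a homeomorphism of $\TT^2=\RR^2/\ZZ^2$ isotopic to the identity. The asymptotic mean velocities of its orbits fill a compact convex subset of the plane, the \emph{rotation set} of Misiurewicz and Ziemian \cite{MZ}. One would like to know which convex sets occur, and whether the smoothness of $f$ forces them to be simple.

Kwapisz \cite{K92} realized every rational polygon by a $C^\infty$ diffeomorphism. Passeggi \cite{P} showed that rational polygons are what one sees for generic homeomorphisms, and Le Calvez and Tal \cite{LT} found convex sets which never occur. Non-polygonal rotation sets were obtained in low regularity: by Kwapisz \cite{K95} for a $C^1$ diffeomorphism built from Denjoy maps, and by Boyland, de Carvalho and Hall \cite{BCH} for homeomorphisms built from inverse limits. All these sets have countably many extreme points. The existence of a rotation set with uncountably many is recorded as an open problem in \cite{GT,FT}.

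We solve this problem in the $C^\infty$ category. In our examples every boundary point of the rotation set is extreme.

\subsection{Definitions}\label{subsec:def}
Let $\Diff^\infty_0(\TT^2)$ be the group of $C^\infty$ diffeomorphisms isotopic to the identity, with the $C^\infty$ topology. If $F:\RR^2\to\RR^2$ lifts $f\in\Diff_0^\infty(\TT^2)$, its rotation set $\Rot(F)$ consists of the limits of the sequences
$$
 \frac{F^{n_j}(p_j)-p_j}{n_j},\qquad p_j\in\RR^2,\quad n_j\to\infty .
$$
It is compact and convex, and it depends upper semicontinuously on $F$ \cite{MZ}. A compact convex set is \emph{strictly convex} if it has nonempty interior and its boundary contains no segment.

If $F^q(p)=p+m$ with $q\geq1$ and $m\in\ZZ^2$, we say that $p$ is periodic with \emph{class} $(m,q)\in\ZZ^3$ and \emph{rotation vector} $m/q$. We shall use the following theorem of Franks \cite{F}: every rational point in the interior of $\Rot(F)$ is the rotation vector of a periodic point. Consequently:
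\begin{equation}\label{eq:Franks}
\parbox{.85\textwidth}{if $\Rot(F)$ has nonempty interior, it is the closure of the set of rotation vectors of periodic points.}
\end{equation}

To a rational point $v\in\RR^2$ we associate the primitive vector $V\in\ZZ^3$ on the ray through $(v,1)$. A convex polygon with rational vertices and nonempty interior is \emph{primitive} if, for each edge $[v,w]$, the pair $V,W$ is part of a basis of $\ZZ^3$. The triangle with vertices $(0,0),(1,0),(0,1)$ is an example.

\subsection{Main results}

\begin{mythm}\label{thm:main}
Let $P$ be a primitive polygon. There is $f_0\in\Diff^\infty_0(\TT^2)$, with a lift $F_0$ such that $\Rot(F_0)=P$, having the following property.

Every $C^\infty$ neighborhood of $f_0$ contains a diffeomorphism $f$ whose lift $F$ close to $F_0$ satisfies:
\begin{enumerate}
 \item $\Rot(F)\supset P$;
 \item $\Rot(F)$ is strictly convex.
\end{enumerate}
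\end{mythm}

The boundary of such a set meets each rational line at most twice. So all but countably many of its extreme points $(a,b)$ are totally irrational, that is, $1,a,b$ are rationally independent. The examples of \cite{BCH} with a totally irrational extreme point are obtained only as homeomorphisms.

Primitive polygons are dense (Appendix \ref{app:polygons}), which gives:

\begin{mycor}\label{cor:dense}
Every nonempty compact convex subset of $\RR^2$ is a Hausdorff limit of strictly convex rotation sets of $C^\infty$ diffeomorphisms.
\end{mycor}

The phenomenon also occurs in the perturbative regime:

\begin{mycor}\label{cor:identity}
Every neighborhood of the identity in $\Diff^\infty_0(\TT^2)$ contains a diffeomorphism with a strictly convex rotation set.
\end{mycor}

\subsection{Comments}

\subsubsection*{Comparison with maps without maximal entropy measure}
Our plan comes from Buzzi's surface diffeomorphisms with no measure of maximal entropy \cite{B}, which build on a construction of Newhouse. Buzzi places infinitely many wiggles along a degenerate homoclinic loop. Each one is tiny, but a long passage near a saddle magnifies it to macroscopic size. The wiggles interact, and he does not try to describe the resulting dynamics. Instead he makes them all push to the same side, and this yields a sharp inequality valid for every orbit.

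We use both features, with displacement in the role of the Lyapunov exponent. Each of our perturbations is made of magnified wiggles and adds one vertex to the rotation set, just outside the middle of an edge. The unwanted orbits are controlled by one-sided inequalities. The main difference is that our perturbations cannot be placed side by side on one loop. Each of them must create two new degenerate loops, one for each new edge, and these must satisfy the same inequalities as the loop they replace.

\subsubsection*{Other sources}
Lemma \ref{lem:amplify} is a form of the theorem of Berger, Gourmelon and Helfter \cite{BGH} on renormalizations of maps close to the identity. We prove the version we need by their strategy, which is to generate a dense subgroup through its Lie algebra. Describing the passage through a saddle-node by incoming and outgoing phases is classical, see \cite{NPT}. The map $f_0$ is built from disjoint straight closed orbits, in the spirit of \cite{K92}. The projective change of rotation set used for Corollary \ref{cor:identity} is of the kind studied in \cite{K02}.

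\subsection{Questions}

\subsubsection*{Are there area-preserving or real-analytic examples?} Our maps have wandering open sets, and our perturbations have small supports.

\subsubsection*{Can a $C^\infty$ diffeomorphism have a round disk as its rotation set?} We buy smoothness with very long transition times. This pushes each new vertex very close to the previous edge, so we cannot prescribe the limit.

\subsection{Outline of the paper and Notations}
Sect.~\ref{sec:gates} defines the structure which is reproduced at each step and states the properties of $f_0$. The perturbations are built in Sect.~\ref{sec:perturb}. Sect.~\ref{sec:control} contains the central estimates, on the displacement of all orbits. The main results are deduced in Sect.~\ref{sec:proofs}. Appendix \ref{app:polygons} deals with primitive polygons and Appendix \ref{app:f0} with the construction of $f_0$.

\subsubsection*{Notations} Smooth means $C^\infty$. A \emph{cut-off} is a smooth function with values in $[0,1]$. For $a\in\RR$ we write $\|a\|:=\dist(a,\ZZ)$. We fix $\eta:=10^{-3}$.

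\section{Gates, circuits and the map $f_0$}\label{sec:gates}

Let $F$ be a lift of $f\in\Diff^\infty_0(\TT^2)$. To keep track of time we use the map $\hat F(p,t):=(F(p),t+1)$ of $\RR^2\times\ZZ$. It commutes with the translations by $\ZZ^3$.

A gate is a rectangle of periodic points which attracts on one side and repels on the other.

\begin{defn}
Let $V=(m,q)\in\ZZ^3$ with $q\geq1$, and let $0<\rho<1/2$. A \emph{gate} of class $V$ and width $\rho$ consists of:
\begin{itemize}
 \item a rectangle $Q=S\times[-\rho,\rho]$, with $S$ a compact interval, and a smooth embedding $\kappa$ of $Q$ in a slice $\RR^2\times\{t_0\}$, whose projection to $\TT^2$ is injective;
 \item a smooth function $\alpha\geq0$ on $S$, whose zero set is a nondegenerate interval $S_0$ in the interior of $S$, such that
 $$\hat F^q\circ\kappa=\kappa\circ T+V\quad\text{on }Q',$$
 where $T$ is the time $1$ map of $\alpha(s)\partial_s$ in $Q$ and $Q'$ is its domain;
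 \item smooth \emph{phase functions} $\lambda^-$ and $\lambda^+$, defined on the parts of $Q$ to the left and to the right of $S_0$, with $\partial_s\lambda^\pm<0$ and $\lambda^\pm\circ T=\lambda^\pm-1$.
\end{itemize}
The sets $\kappa(Q)+k$, $k\in\ZZ^3$, are the \emph{copies} of the gate. Its \emph{entrance} is $Q\setminus T(Q')$ and its \emph{exit} is $Q\setminus Q'$.
\end{defn}

A finite family of gates is \emph{separated} if their projections to $\TT^2$ are disjoint and if, for each of them, the sets $\hat F^j(\kappa(Q'))$, $0<j<q$, meet no copy of any gate. Given such a family, a \emph{chain} is like an orbit of $\hat F$, except that each time it lands in a copy of a gate it may jump to any point of that copy before the next iteration. A \emph{cycle} is a chain invariant under translation by some $(m,q)\in\ZZ^3$ with $q\geq1$, which is its \emph{class}.

A chain which leaves a copy of a gate from $Q'$ lands, $q$ steps later, in the copy translated by $V$. This is the only way to land outside the entrance. Hence the visits to a gate group into \emph{passages}, which begin by landing in the entrance and end by leaving from the exit. A cycle may also be \emph{trapped} in a gate by one endless passage. Its class is then a positive multiple of $V$.

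We use gates in pairs. Let $(V,C,W)$ be a basis of $\ZZ^3$, and let $(x,y,z)$ be the coordinates in this basis. Take a gate of class $V$ and a gate of class $W$, both of width $\rho$. We attach a \emph{label} in $\RR\times\frac12\ZZ\times\RR$ to the points of their copies, as follows:
$$
\begin{array}{l|cc}
 &\text{left of }S_0&\text{right of }S_0\\ \hline
 \kappa(s,z)+k\text{ in the $V$-gate}& k+(\lambda^-(s,z),0,z)&k+(\lambda^+(s,z),\tfrac12,z)\\
 \kappa(s,x)+k\text{ in the $W$-gate}& k+(x,\tfrac12,\lambda^-(s,x))&k+(x,1,\lambda^+(s,x))
\end{array}
$$
Without jumps, the label does not change from one visit of a passage to the next. A complete passage increases $y$ by $1/2$. We call $(x,z)$ the \emph{position}. An \emph{excursion} is a piece of chain which goes from an exit of one of the two gates to an entrance of one of them, and meets neither in between. It may jump in the other gates of the family.

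\begin{defn}\label{def:circuit}
These data form a \emph{circuit} if there is an integer $K\geq0$ such that:
\begin{enumerate}
 \item[(C1)] If an exit point has a label with $\|x\|\leq\rho$ and $\|z\|\leq\rho$, its orbit next meets a gate at an entrance point of the circuit with the same label.
 \item[(C2)] From the beginning to the end of any excursion, $y$ does not increase, while $x-K\ce y$ and $z-K\fl y$ do not decrease.
 \item[(C3)] The class of any cycle which avoids both gates satisfies $y\leq0$, $x-Ky\geq0$ and $z-Ky\geq0$.
\end{enumerate}
The \emph{ends} of the circuit are the rotation vectors $v,w$ of the classes $V,W$. A \emph{network} for $F$ is a separated family of gates, partitioned into circuits.
\end{defn}

Condition (C1) provides a degenerate heteroclinic loop through the two gates. Condition (C2) says that all other connections between them lie on one side of this loop.

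\begin{rem}\label{rem:sym}
The two gates play symmetric roles: exchange $x$ and $z$ and shift $y$ by $1/2$. Moreover the width can be changed at will. Indeed, let $\chi$ be an odd increasing diffeomorphism of $\RR$ commuting with the integer translations. Replacing $x,z$ by $\chi(x),\chi(z)$ in all labels gives a circuit of width $\chi(\rho)$, because $K$ is an integer.
\end{rem}

\begin{prop}\label{prop:f0}
Let $P$ be a primitive polygon. There is $f_0\in\Diff_0^\infty(\TT^2)$ with a lift $F_0$ such that:
\begin{enumerate}
 \item $\Rot(F_0)=P$;
 \item $F_0$ has a network with one circuit for each edge of $P$, whose ends are the endpoints of that edge.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{app:f0}. Nothing else about $f_0$ will be used.

\section{Perturbations}\label{sec:perturb}

This section and the next one prove the following induction step.

\begin{prop}\label{prop:split}
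Let $F$ have a network, and select one circuit, with basis $(V,C,W)$. Let $\mathcal N$ be a $C^\infty$ neighborhood of the identity. For all large integers $N,N'$ there is $h\in\mathcal N$, supported in the two gates of this circuit, with the following properties. Put $U:=C+NV+N'W$.
\begin{enumerate}
 \item\label{item:new} $f\circ h$ has a network obtained by replacing the selected circuit by two circuits. Their gates have classes $V,U$ and $W,U$, and are contained in the two removed gates.
 \item\label{item:support} There are two nonzero linear forms on $\RR^3$, vanishing at $V$ and at $W$ respectively, which are nonnegative on the class of every cycle of the new network.
\end{enumerate}
\end{prop}

Here $h$ is lifted so as to preserve each copy of the two gates. By Remark \ref{rem:sym} we assume that the selected circuit has width $0.49$.

\subsection{Magnifying wiggles}
We first show that a slow drift can apply any prescribed map to the phase and the transverse coordinate.

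Fix compact intervals $A_0\subset\operatorname{int}A_1$. Let $\mathcal D$ be the group of smooth diffeomorphisms of the $(u,z)$-plane which commute with $(u,z)\mapsto(u+1,z)$ and are the identity for $z\notin A_1$. It carries the $C^\infty$ topology. Vector fields on this plane will be $1$-periodic in $u$ and supported in $\{z\in A_1\}$.

A \emph{device} on a compact interval $I$ is a smooth function $\sigma>0$ on $I$ together with a smooth family of vector fields $\xi_s=\xi^1_s\partial_u+\xi^2_s\partial_z$, $s\in I$. We require that $\xi_s=0$ near $\partial I$ and $1+\sigma\xi^1>0$. The \emph{output} of the device is the element of $\mathcal D$ obtained by integrating $\xi_s$ over $I$. Given a primitive $\tau$ of $1/\sigma$, define a vector field on $I\times\RR$, $1$-periodic in the time $t$, by
\begin{equation}\label{eq:device}
 Z(t,s,z):=\frac{\sigma(s)}{1+\sigma(s)\xi^1_s(u,z)}\bigl(\partial_s+\xi^2_s(u,z)\partial_z\bigr),\qquad u:=t-\tau(s).
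\end{equation}
Along its trajectories $du/ds=\xi^1_s$ and $dz/ds=\xi^2_s$. So crossing $I$ transforms $(u,z)$ by the output. The norms of $Z$ do not depend on the choice of $\tau$.

\begin{lem}\label{lem:amplify}
Let $g$ be obtained by integrating a time-dependent vector field supported in $\{z\in A_0\}$. For all $I$, $r<\infty$ and $\eps>0$, and all small enough $\sigma_0>0$, there is a device on $I$ with output $g$, such that $\sigma=\sigma_0$ near $\partial I$ and $\|Z\|_{C^r}<\eps$.
\end{lem}

\begin{proof}
Call $g\in\mathcal D$ \emph{cheap} if it satisfies the conclusion. By subdividing $I$, a composition of cheap maps is cheap.

\smallskip\noindent\emph{Step 1: flows of fields $\xi$ which do not depend on $u$ are cheap.} Take $\sigma=\sigma_0$ and $\xi_s=b(s)\xi$, where $b$ is a bump function with integral $1$. Then $Z$ is autonomous and tends to $0$ with $\sigma_0$.

\smallskip\noindent\emph{Step 2: for fixed $I,r,\eps$, the conclusion holds for all $g$ in a neighborhood of the identity in $\mathcal D$.} Let $\theta$ be a cut-off supported in the interior of $I$ and equal to $1$ on a subinterval $I'$. Fix $\sigma_*>0$ so small that $\sigma:=\sigma_0(1-\theta)+\sigma_*\theta$ has $C^r$ norm less than $\eps/2$ for all $\sigma_0\leq\sigma_*$. Run the linear isotopy from the identity to $g$ inside $I'$, and let $\xi_s$ be its generator. On $I'$ the function $\tau$ is affine with the fixed slope $1/\sigma_*$. Hence $Z-\sigma\partial_s\to0$ as $g\to\mathrm{id}$, uniformly in $\sigma_0$.

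\smallskip\noindent\emph{Step 3: wiggles are cheap.} Choose an increasing diffeomorphism $\omega:\operatorname{int}A_1\to\RR$ with $\omega'=1$ on $A_0$ and with $|\omega|=\exp\exp(1/d)$ near $\partial A_1$, where $d$ is the distance to $\partial A_1$. The functions $a:=1/\omega'$ and $\omega/\omega'$ extend smoothly by zero. In the coordinate $\omega$, the time $1$ map of $p(u)a(z)\partial_z$ is
$$g_p:(u,\omega)\mapsto(u,\omega+p(u)),$$
and the flow of $(\omega/\omega')\partial_z$ is $e_L:(u,\omega)\mapsto(u,e^L\omega)$. Therefore
$$ g_p=e_L\circ g_{e^{-L}p}\circ e_{-L}. $$
Cut $I$ in three. For $L$ large, the small wiggle $g_{e^{-L}p}$ is realized on the middle part by Step 2. The maps $e_{\pm L}$ are then realized on the other two parts by Step 1.

\smallskip\noindent\emph{Step 4: density.} The maps of Steps 1 and 3 generate a group $\Gamma$ of cheap maps. Let $\mathfrak g$ be the set of vector fields whose flows lie in the closure $\overline\Gamma$. It is closed. It is a vector space by Trotter's product formula, which converges in every $C^r$ norm (apply the usual statement to the flows induced on jets). It is invariant under $\overline\Gamma$, hence stable under Lie brackets.

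Fix a periodic function $p$. The fields $k(z)\partial_z$ such that $p(u)k(z)\partial_z\in\mathfrak g$ form an ideal in the Lie algebra of the fields on $\RR$ supported in $A_1$. This ideal contains $a\partial_z$, and $a=1$ on $A_0$. Taking the bracket with a field equal to $\frac12z^2\partial_z$ on $A_0$, we see that it contains some $a_1\partial_z$ with $a_1=z$ on $A_0$. For $k$ supported in $A_0$,
$$[a\partial_z,zk\partial_z]-[a_1\partial_z,k\partial_z]=2k\partial_z ,$$
so $p(u)k(z)\partial_z\in\mathfrak g$. By Fourier expansion, $B(u,z)\partial_z\in\mathfrak g$ for every $B$ supported in $\{z\in A_0\}$. Next,
$$[a_1(z)\partial_u,B\partial_z]=z\,(\partial_uB)\,\partial_z-B\partial_u,$$
so $B\partial_u\in\mathfrak g$ as well. Thus $\mathfrak g$ contains all the fields supported in $\{z\in A_0\}$.

The given map $g$ is a limit of compositions of flows of such fields, so $g\in\overline\Gamma$. Write $g=g'\circ g''$ with $g''\in\Gamma$ and with $g'$ in the neighborhood given by Step 2 for the right half of $I$. Realizing $g''$ on the left half ends the proof.
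\end{proof}

\subsection{Opening a gate}
We now let orbits cross the $V$-gate, except in a thin band where a smaller gate remains.

\begin{lem}\label{lem:open}
Let $G$ be the time $1$ map of a $\ZZ^2$-periodic vector field of the $(x,z)$-plane, supported in $\{\|z\|\leq0.4\}$. Let $J=[z_0-\eta,z_0+\eta]$ with $z_0=\pm\frac14$. Fix a neighborhood of $S_0$ in $S$. For every large integer $N$ there is $h\in\mathcal N$, supported in the interior of the $V$-gate over that neighborhood, with the following properties.

The map $f\circ h$ has a gate $Q_*=S_*\times J\subset S_0\times J$ of class $V$. Its phase functions $\lambda_*^\pm$ depend only on $s$ and satisfy $\inf\lambda_*^+\geq\sup\lambda_*^-+3$. Give the points $\kappa(s,z)+k$ on its two sides the position $(k_x+\lambda_*^\pm(s),k_z+z)$.

Consider an orbit of $f\circ h$ landing in the entrance of the $V$-gate with position $(x,z)$, and put $(x_1,z_1):=G(x,z)$.
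\begin{enumerate}
 \item If $z_1\notin J+\ZZ$, the orbit misses $Q_*$. If it reaches the exit, it does so with position $(x_2+N,z_1)$, where $x_2\geq x_1$. When $\dist(z_1,J+\ZZ)\geq\eta$ and $\|z_1\|\leq0.45$, it does reach the exit, and $x_2=x_1$.
 \item If $z_1\in J+\ZZ$, it reaches the entrance of $Q_*$ with position $(x_1,z_1)$.
\end{enumerate}
Finally, an orbit leaving the exit of $Q_*$ with position $(x_2,z_2)$ reaches the exit of the $V$-gate with position $(x_2+N,z_2)$.
\end{lem}

\begin{proof}
We work in the copies $\kappa(Q)+tV$, $t\in\ZZ$, and use $t$ as the time. Let $\tau^\pm$ be primitives of $1/\alpha$ on the two sides of $S_0$. On each side the label satisfies $x=\psi^\pm_z(t-\tau^\pm(s))$. Here $\psi_z^\pm$ is an increasing diffeomorphism of $\RR$, smooth in $z$, which commutes with the integer translations. Choose the additive constants in $\tau^\pm$ so that $\psi^-_z(u)\leq u\leq\psi_z^+(u)$.

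Let $c(z)$ be a cut-off equal to $1$ for $|z|\leq0.45$ and to $0$ for $|z|\geq0.46$. Put
$$
\begin{aligned}
 g^-(u,z)&:=\bigl(c(z)\,\psi^-_z(u)+(1-c(z))u,\ z\bigr),\\
 g^+(u,z)&:=\bigl(c(z)\,(\psi^+_z)^{-1}(u)+(1-c(z))u,\ z\bigr).
\end{aligned}
$$
Their first coordinates are at least $\psi_z^-(u)$ and $(\psi^+_z)^{-1}(u)$ respectively, with equality for $|z|\leq0.45$. Lemma \ref{lem:amplify} applies to $g^+$ and, on $\{|z|\leq\frac12\}$, to $G\circ g^-$, with $A_0=[-0.46,0.46]$ and $A_1=[-0.47,0.47]$.

Take disjoint intervals $I_1<I_2<I_3<I_4$ inside $S_0$. Let $\theta(s)$ be a cut-off equal to $1$ on $S_0$ and supported very close to it. Start from the field $(\alpha+\sigma_0\theta)\partial_s$ and change it as follows.
\begin{enumerate}
 \item[(a)] On $I_1$ and $I_3$, insert devices with outputs $G\circ g^-$ and $g^+$.
 \item[(b)] On $I_4$, multiply by $1-c_4\theta_4(s)$, where $0\leq c_4<1$ and the cut-off $\theta_4$ equals $1$ on some subinterval.
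 \item[(c)] On $I_2$, multiply by $1-\theta_2(s)\theta_J(z)$. The cut-off $\theta_2$ equals $1$ exactly on a nondegenerate subinterval. The cut-off $\theta_J$ equals $1$ on $J$ and vanishes at distance $\geq\eta$ from $J$.
 \item[(d)] Multiply the difference with $\alpha\partial_s$ by a cut-off equal to $1$ for $|z|\leq0.47$ and to $0$ for $|z|\geq0.48$.
\end{enumerate}
(The supports of $\theta_2,\theta_4$ are interior to $I_2,I_4$.) Let $T'$ be the resulting map from time $0$ to time $1$, and let $h:=T^{-1}\circ T'$. By Lemma \ref{lem:amplify} we can arrange that $h\in\mathcal N$ for all values of $c_4$. The return map of $f\circ h$ on $Q'$ is $T'$.

After (a) and (b) we have a positive function $\sigma$ on all of $S$. Let $\tau$ be the primitive of $1/\sigma$ which equals $\tau^-$ near the entrance. Near the exit, $\tau-\tau^+$ is a constant. It depends continuously on $c_4$ and tends to $\infty$ as $c_4\to1$. We choose $c_4$ so that it equals $N$.

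Now follow $(u,z)$, where $u=t-\tau(s)$. On $I_1$ it is transformed by $G\circ g^-$, and on $I_3$ by $g^+$. The changes (c) and (d) slow down the motion along lines $z=\mathrm{const}$. So they can only increase $u$ or prevent the crossing. At the exit, the label has first coordinate $\psi_z^+(u+N)=\psi_z^+(u)+N$. Together with the properties of $g^\pm$, this gives (1).

Over $I_2\times J$ the field is $\sigma_0(1-\theta_2(s))\partial_s$. So $S_*\times J$ is a gate if $S_*\subset I_2$ is an interval slightly larger than $\{\theta_2=1\}$. Let $\lambda_*^-(s)$, respectively $\lambda^+_*(s)$, be the value of $u$ at the left, respectively right, end of $I_2$ on the trajectory which is at $s$ at time $0$. This gives (2) and the last claim. Since $\lambda_*^\pm\to\pm\infty$ on approaching $\{\theta_2=1\}$, the inequality between them holds when $S_*$ is small enough.
\end{proof}

\subsection{Construction}\label{subsec:construction}
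We now choose the maps $G$ for the two gates. Put
$$
 \ell(x,z):=x+\tfrac34(z-\tfrac14),\qquad
 B_1:=\{|\ell|\leq\eta,\ |z-\tfrac14|\leq\tfrac12+\eta\}.
$$
This is a thin strip around the segment through the three \emph{stops}
\begin{equation}\label{eq:stops}
 (-\tfrac38,\tfrac34),\qquad(0,\tfrac14),\qquad(\tfrac38,-\tfrac14).
\end{equation}
Let $\gamma(z)\geq0$ be smooth, positive exactly where $\eta<|z-\frac14|<\frac12+\eta$, and equal to one and the same constant near $-\frac14$ and near $\frac34$. Let $\varphi$ be the time $1$ map of $-\gamma\partial_z$. Multiplying $\gamma$ by a large constant, we ensure that $\varphi(\frac34)$ and $\varphi^{-1}(-\frac14)$ lie in $(\frac14-2\eta,\frac14+2\eta)$. On $\{\gamma>0\}$, let $\Phi$ be the primitive of $1/\gamma$ which vanishes at $-\frac14$ and at $\frac34$. Then $\Phi\circ\varphi=\Phi-1$.

Fix $0<\rho'<\eta$ so small that the interval $J'\subset(-\frac14-\eta,-\frac14+\eta)$ defined by $\Phi(J')=[-\rho',\rho']$ has the following properties: $\gamma$ is constant on $J'\cup(J'+1)$, and
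\begin{equation}\label{eq:onestep}
 \varphi(J'+1)\cup\varphi^{-1}(J')\subset(\tfrac14-2\eta,\tfrac14+2\eta).
\end{equation}
Let $\beta$ be a cut-off supported in $(-\eta,\eta)$ and equal to $1$ on $[-\rho',\rho']$. Let $G_1$ be the time $1$ map of the field
$$\beta(\ell)\,\gamma(z)\,\bigl(\tfrac34\partial_x-\partial_z\bigr)$$
on $B_1$, extended $\ZZ^2$-periodically. It preserves $\ell$, does not decrease $x$ and does not increase $z$. Finally, put
$$
 R_1:=\{|\ell|\leq\rho',\ |z-\tfrac14|\leq2\eta\},\qquad
 J_1:=[-\tfrac14-\eta,-\tfrac14+\eta]+\ZZ.
$$
Transporting by $\iota(x,z):=(z-\frac12,x)$, we get $B_2:=\iota(B_1)$, $R_2:=\iota(R_1)$, $G_2:=\iota G_1\iota^{-1}$ and the set $J_2:=J_1-\frac12$ of values of $x$.

We shall use only the following facts about the relative position of these two sets of data. They remain true when the indices $1,2$ and the coordinates $x,z$ are exchanged.
\begin{enumerate}
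 \item[(P1)] The integer translates of $B_1$ and $B_2$ are pairwise disjoint. Indeed $|x|\leq0.4$ and $|x+z-\frac14|<\frac17$ on $B_1$, while $|z|\leq0.4$ and $|x+z+\frac14|<\frac17$ on $B_2$.
 \item[(P2)] On $R_2$ we have $|z|\leq3\eta$.
 \item[(P3)] Within $10\eta$ of the stops \eqref{eq:stops}, $\dist(x,J_2)\geq\eta$ and $\|x\|,\|z\|\leq0.45$.
\end{enumerate}

Left of $S_0$ in the $W$-gate, the position is a smooth chart. Its $z$-coordinate tends to $-\infty$ as $s$ approaches $S_0$. So there is a rectangle $Q_1$ in that region, disjoint from the entrance, whose set of positions is $R_1-(0,j)$ for some integer $j$. Likewise there is a rectangle $Q_2$ in the $V$-gate whose set of positions is an integer translate of $R_2$.

Apply Lemma \ref{lem:open} to the $V$-gate, with $G_2$, $J_1$ and $N$. Apply its symmetric version to the $W$-gate, with $G_1$, $J_2$ and $N'$. Take the supports to the right of $Q_2$ and $Q_1$, and away from the exits. Take $N,N'\geq K+3$. We let $h$ be the product of the two perturbations, which we may assume to lie in $\mathcal N$. We narrow the two gates $Q_*$ to the transverse intervals $J'$ and $J'+\frac12$, and call the results $Q_V$ and $Q_W$.

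The new circuits will be $(Q_V,Q_1)$ and $(Q_W,Q_2)$.

\section{Control of the displacements}\label{sec:control}

In this section, chains are those of $f\circ h$, with jumps in the four new rectangles and in the gates of the unselected circuits. Since $h$ and the new jumps act inside the two old gates, \emph{every new chain is an old chain}. In particular (C2) and (C3) for the old circuit apply to it.

\subsection{Division of a chain}
From now on we use coordinates in the basis $(V,U,W)$. Accordingly we replace each old label $(x,y,z)$ by
$$(x-N\ce y,\ y,\ z-N'\fl y).$$
This removes the shifts by $N$ and $N'$ from Lemma \ref{lem:open}. Property (C1) is unchanged.

Consider a chain made of complete passages through the old gates and of old excursions. Its position evolves by the following \emph{moves}. A passage through the $V$-gate consists of three moves, in this order.
\begin{enumerate}
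 \item[(V1)] If the position lies in a translate of $R_2$, the chain meets $Q_2$ once, and the position may jump within that translate.
 \item[(V2)] The position is replaced by its image under $G_2$.
 \item[(V3)] If $z\notin J_1$, then $z$ is unchanged and $x$ does not decrease. If $z\in J_1$, the chain makes a passage through $Q_V$, during which $z$ stays in the same component of $J_1$ and $x$ increases by at least $3$.
\end{enumerate}
(If $z\in J_1$ and the chain misses $Q_V$, it is trapped in the old gate.) A passage through the $W$-gate consists of the symmetric moves (W1), (W2), (W3), involving $R_1$ and $Q_1$, then $G_1$, then $J_2$ and $Q_W$. We agree that $y$ increases by $1/2$ at the moves (V2) and (W2). So $\fl y$ increases only at (W2). Finally, by (C2) and the choice of $N,N'$:
\begin{enumerate}
 \item[(E)] In an old excursion $y$ does not increase. If $\ce y$ drops by $a\geq0$ and $\fl y$ drops by $b\geq0$, then $x$ increases by at least $3a$ and $z$ by at least $3b$.
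\end{enumerate}

A cycle which cannot be divided into moves is trapped in an old gate, or avoids both old gates. We call it \emph{exceptional}. Its class is a positive multiple of $V$ or $W$, or is subject to (C3). In all cases it satisfies
\begin{equation}\label{eq:exceptional}
 y\leq0,\qquad x\geq-3y,\qquad z\geq-3y.
\end{equation}

\subsection{Two counters}
We attach two integers to each stage of a chain. The first is
$$i:=\fl{z-\tfrac14}.$$
The second, $n$, is one of the numbers
$$n^+:=\fl{z+\tfrac14+\eta},\qquad n^-:=\ce{z-\tfrac34-\eta}.$$
They are equal if $z\notin J_1$, and $n^+=n^-+1$ if $z\in J_1$. In a $V$-passage we use $n^+$ before (V3) and $n^-$ after it. In a $W$-passage we use $n^-$ before (W2) and $n^+$ after it. In all cases $z-n\in[-\frac14-\eta,\frac34+\eta]$. Let $n_2$ be the counter defined symmetrically from $x+\frac12$.

\begin{lem}\label{lem:counters}
The counter $i$ can decrease only at a jump in $Q_1$. The counter $n$ can decrease only at a passage through $Q_V$, where it drops by $1$. Along a piece of chain with no such jump or passage, the four quantities
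$$i,\qquad n,\qquad i+\fl y,\qquad n+n_2$$
do not decrease.
\end{lem}

\begin{proof}
The coordinate $z$ can decrease in four ways.
\begin{itemize}
 \item At (V1). By (P2), both counters are unchanged.
 \item At a passage through $Q_V$. Then $i$ is unchanged, and $n$ goes from $n^+$ to $n^-$.
 \item At (W1), that is, at a jump in $Q_1$. Then $n$ is unchanged.
 \item At (W2), inside some $B_1+(j,k)$. The level $z=k+\frac14$ is not crossed, so $i$ is unchanged. Moreover $n^-\leq k$ before the move and $n^+\geq k$ after it.
\end{itemize}
There are two other changes from $n^+$ to $n^-$. One is (V3) with $z\notin J_1$, where $n^+=n^-$. The other is an excursion from the $W$-gate to itself, where $\fl y$ drops and so $z$ increases by at least $3$. This proves the first two claims.

When $\fl y$ drops by $b$, the counter $i$ increases by at least $3b$. By symmetry, $n_2$ decreases only at passages through $Q_W$, and then by $1$. Such a passage increases $n$ by at least $3$.
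\end{proof}

\subsection{The new gates and their loop}
By symmetry it suffices to treat the pair $(Q_V,Q_1)$. On the two sides of these rectangles we define new labels by
\begin{equation}\label{eq:newlabels}
 x':=\ell(x,z)+\frac n4,\qquad y':=-\frac{n+i+1}2,\qquad z':=\fl y+\Phi(z-n).
\end{equation}
Translation by $(k_x,k_y,k_z)$ adds $(k_x+k_z,-k_z,k_y)$ to them. These are the coordinates of the same vector in the basis $(V,V-W,U)$ of $\ZZ^3$, which will be the basis of the new circuit. Up to translation, the labelled points are as follows:
\begin{equation}\label{eq:table}
\begin{array}{l|cccc}
 &z&n&i&y'\\ \hline
 \text{exit side of }Q_V&\in J'+1&0&0&-1/2\\
 \text{entrance side of }Q_1&\text{just above }1/4&0&0&-1/2\\
 \text{exit side of }Q_1&\text{just below }1/4&0&-1&0\\
 \text{entrance side of }Q_V&\in J'&0&-1&0
\end{array}
\end{equation}
In particular $\ce{y'}=-n$ and $\fl{y'}=-i-1$.

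\begin{lem}\label{lem:loop}
$Q_V$ and $Q_1$ are gates of width $\rho'$ and of classes $V$ and $U$, with the labels \eqref{eq:newlabels}. They satisfy (C1). The new family of gates is separated.
\end{lem}

\begin{proof}
Take an orbit whose position, just after (W2), is within $10\eta$ of a stop. By (P1), (P3), Lemma \ref{lem:open} and the old property (C1), it goes through (W3), one excursion, (V1) and (V2) with no change of position and without meeting any gate of the new family. Near the middle stop, the same holds for (V3) and the next excursion, and the orbit returns to the $W$-gate with $y$ increased by $1$.

Hence the return map of $Q_1$ is $G_1$, with class $U$. In the coordinates $s=-z$ and $x'=\ell$ it is the time $1$ map of $\gamma(-s)\partial_s$. So $Q_1$ is a gate with phase $\Phi$, and its intermediate iterates avoid all gates. The same holds for $Q_2$. For the remaining gates, separation is inherited from the old family. On $Q_V$ we use $\Phi$ as the transverse coordinate. It is the same on both sides, because $\Phi(z+1)=\Phi(z)$ on $J'$. On each side $x'$ differs from $x$ by a function of $z$, so it defines a phase function.

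Let us check (C1). Up to translation, an exit point of $Q_V$ with $\|x'\|\leq\rho'$ has $z\in J'+1$ and $|\ell|\leq\rho'$. It is near the first stop. Its orbit reaches the $W$-gate with the same position, and $G_1$ takes it into $R_1$ by \eqref{eq:onestep}. So it lands in the entrance of $Q_1$ during the next $W$-passage.

By \eqref{eq:onestep} again, an exit point of $Q_1$ with $\|z'\|\leq\rho'$ has $z\in\varphi^{-1}(J')$, up to translation. The map $G_1$ takes it near the third stop, with $z\in J'$. So it lands in the entrance of $Q_V$ during the next $V$-passage.

In both cases $\ell$, $n$ and $i$ are unchanged, $\fl y$ increases by $1$ and $\Phi$ decreases by $1$. The label is therefore preserved.
\end{proof}

\subsection{The one-sided inequalities}

\begin{lem}\label{lem:onesided}
The pair $(Q_V,Q_1)$ satisfies (C2) and (C3) for some integer $K'$.
\end{lem}

\begin{proof}
Consider an excursion for this pair, and write $\Delta$ for increments along it. Lemma \ref{lem:counters} gives $\Delta n\geq0$ and $\Delta i\geq0$, hence $\Delta y'\leq0$. We must show that
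\begin{equation}\label{eq:goal}
 \Delta x'\geq-K'\Delta n\qquad\text{and}\qquad\Delta z'\geq-K'\Delta i.
\end{equation}
On the entrances and exits, the differences $x'-(n+n_2)$ and $z'-\fl y$ are bounded. So Lemma \ref{lem:counters} gives a constant $M$ with $\Delta x'\geq-M$ and $\Delta z'\geq-\Delta i-M$. Take $K'\geq M+1$. It remains to prove the first inequality of \eqref{eq:goal} when $n$ is constant, and the second when $i$ is constant.

\smallskip\noindent\emph{Case 1: $n$ is constant.} We may assume $n=0$. Then $x'=\ell$, and the position stays in the band $-\frac14-\eta\leq z\leq\frac34+\eta$. Within this band, the set $\{\|\ell\|\leq\eta\}$ is a union of translates of $B_1$.

Fix $c$ with $\|c\|\leq\eta$. We claim that each of the conditions $\ell\geq c$ and $\ell>c$, once true, remains true. A nontrivial move (V1) or (V2) joins two points of the band which lie in the same translate of $B_2$. The segment between them misses $\{\ell=c\}$ by (P1). The move (W2) preserves $\ell$. There is no passage through $Q_W$, since it would increase $n$. The other moves decrease neither $x$ nor $z$. This proves the claim.

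As $i$ does not decrease, \eqref{eq:table} shows that at least one end of the excursion lies in $Q_1$. Let $c$ be the value of $\ell$ at that end, so that $\|c\|\leq\rho'$. If it is the beginning, the claim gives $\ell\geq c$ at the end. If it is the end, the claim excludes $\ell>c$ at the beginning. In both cases $\Delta x'\geq0$.

\smallskip\noindent\emph{Case 2: $i$ is constant.} By (E), $\fl y$ never drops. So $\Delta\fl y$ is the number $j$ of moves (W2). Apart from these moves, $z$ decreases only at (V1), where it stays within $3\eta$ of one integer.

Suppose first that both ends lie in $Q_V$. At both ends $|\Phi(z-n)|\leq\rho'$, so $\Delta z'\geq1-2\rho'>0$ if $j\geq1$. If $j=0$, then $z$ never falls below its initial value, which is not within $3\eta$ of an integer. Both ends lie over the same translate of $J'$, so $\Delta z'\geq0$.

Otherwise, since $n$ does not decrease, \eqref{eq:table} shows that the excursion joins one of the two gates to the other and that $n$ is constant. Assume $n=0$. By the proof of Lemma \ref{lem:counters}, a nontrivial move (W2) then takes place in a horizontal translate of $B_1$. As $\beta\leq1$, every move (W2) takes $z$ to a value at least $\varphi(z)$.

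Let $(z_k)_{0\leq k\leq j}$ be the orbit of $\varphi$ which agrees with the $z$-coordinate of the excursion at the end lying in $Q_V$. By \eqref{eq:onestep}, no $z_k$ is within $3\eta$ of an integer. Compare $z$ with $z_k$ when $k$ moves (W2) have been made. Since $\varphi$ is increasing, each of the conditions $z\geq z_k$ and $z>z_k$, once true, remains true. Arguing as in Case 1, we get $z\leq z_0$ at the beginning and $z\geq z_j$ at the end. Hence $\Delta\Phi\geq-j$, which means $\Delta z'\geq0$. This proves (C2).

\smallskip
For (C3), let $(x,y,z)$ be the class of a cycle which avoids $Q_V$ and $Q_1$. We have
$$z\geq0,\qquad x+z\geq0,\qquad y+z\geq0.$$
For an exceptional cycle this follows from \eqref{eq:exceptional}. Otherwise it follows from the monotonicity of $n$, $n+n_2$ and $i+\fl y$. The new coordinates of the class are $(x+z,-z,y)$, so (C3) holds for any $K'\geq1$.
\end{proof}

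\subsection{Proof of Proposition \ref{prop:split}}
Lemmas \ref{lem:loop} and \ref{lem:onesided} and their symmetric versions provide the two new circuits. The unselected circuits remain circuits. Indeed their return maps and the orbits in (C1) avoid the two old gates, and every new chain is an old chain. This proves item \eqref{item:new}.

For item \eqref{item:support}, consider the quantity $\fl{z+\frac12}+2\fl y$. A $V$-passage leaves both terms unchanged. A $W$-passage increases $\fl y$ by $1$ and decreases $z$ by less than $2$. By (E), the quantity does not decrease in an excursion. So $z+2y\geq0$ for the class of any cycle which is not exceptional. By \eqref{eq:exceptional} this holds for exceptional cycles too. The form $z+2y$ vanishes at $V$. Symmetrically, $x+2y$ is a suitable form vanishing at $W$.\qed

\section{Proof of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
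Take $f_0$ and its network from Proposition \ref{prop:f0}, and fix a point $o$ in the interior of $P$. We define maps $f_j$ with networks by induction. To pass from $f_j$ to $f_{j+1}$, apply Proposition \ref{prop:split} in turn to each circuit of the $j$th network.

Consider a circuit with ends $v,w$, and let $q_V,q_W$ be the periods of its gates. We take $N=Lq_W$ and $N'=Lq_V$ with $L$ large. The rotation vector $u$ of $U$ then tends to the midpoint of $[v,w]$ as $L\to\infty$. So we can ensure that:
\begin{itemize}
 \item $u$ lies in the open angular sector with vertex $o$ spanned by $v$ and $w$;
 \item $|u-v|$ and $|u-w|$ are at most $\frac23|v-w|$.
\end{itemize}
Moreover $u,v,w$ are not collinear, because $(V,U,W)$ is a basis. For each $j$, the sectors of the circuits of the $j$th network tile the plane.

The perturbations can be taken as small as we like. So we may assume that $f_j$ converges to a $C^\infty$ diffeomorphism $f$ in the prescribed neighborhood of $f_0$. The lifts $F_j$ converge to a lift $F$. Put $R:=\Rot(F)$.

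Let $v$ be an end of some circuit, with class $V=(m,q)$. Every later network has a gate of class $V$. So the equation $F_j^q(p)=p+m$ has a solution for all large $j$, and by compactness it has one for $F$. Hence $v\in R$. In particular $R\supset P$.

All the perturbations made after a given step are supported in the gates present at that step. So the periodic orbits of $f$ are cycles for each of our networks. By item \eqref{item:support} of Proposition \ref{prop:split} and by \eqref{eq:Franks}, some nonzero affine function is nonnegative on $R$ and vanishes at $v$. Thus all the ends lie on $\partial R$.

The ends stay away from $o$, and the distance between the two ends of a circuit tends to $0$ uniformly as $j\to\infty$. So the angles of the sectors tend to $0$. If $\partial R$ contained a segment, this segment would contain the whole part of $\partial R$ lying in some sector. The corresponding points $v,u,w$ would be collinear, which is false. Hence $R$ is strictly convex.
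\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Approximate the given set by a primitive polygon $P$ (Lemma \ref{lem:polygons}) and apply Theorem \ref{thm:main}. The rotation set of $F$ contains $P$. By upper semicontinuity it lies in any given neighborhood of $P$ when $f$ is close enough to $f_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:identity}]
Let $g$ be a diffeomorphism given by Theorem \ref{thm:main}, written in coordinates $(u,z)$. By the fragmentation lemma, it is a finite composition of maps, each obtained by integrating a time-dependent vector field supported in an annulus $\{z\in A_0\}$ with $A_0$ of length less than $1$. This decomposition determines a lift $G$ of $g$.

Using Lemma \ref{lem:amplify}, place devices with these outputs on successive disjoint intervals of the circle $\RR/\ZZ$ with coordinate $s$. Use the field $\sigma_0\partial_s$ elsewhere, and slow it down on one more interval so that $N:=\int_0^1ds/\sigma$ is a large integer. Formula \eqref{eq:device} gives a time-periodic vector field on the $(s,z)$-torus, as small as we like in any $C^r$ norm. Let $H$ be its time $1$ map on $\RR^2$.

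The coordinate $s$ increases along trajectories, and consecutive crossings of $\{s\in\ZZ\}$ are related by $(t,z)\mapsto G(t,z)+(N,0)$. Hence $G$ has a periodic point of class $(m_1,m_2,q)$ if and only if $H$ has one of class $(q,m_2,m_1+Nq)$. For $N$ large, the projective map $(a,b)\mapsto(1,b)/(a+N)$ is defined near $\Rot(G)$. It matches the periodic rotation vectors of $G$ with those of $H$. So $\Rot(H)$ has interior and, by \eqref{eq:Franks}, is the image of $\Rot(G)$. It is therefore strictly convex.
\end{proof}

\appendix

\section{Primitive polygons}\label{app:polygons}

\begin{lem}\label{lem:polygons}
Every nonempty compact convex subset of $\RR^2$ is a Hausdorff limit of primitive polygons.
\end{lem}

\begin{proof}
Start from an approximating rational polygon with an even number of vertices. We move every second vertex slightly. Let $w$ be such a vertex, and let $V_1,V_2$ be the primitive vectors of its neighbors. Let $\mu$ be the primitive integer linear form which vanishes at $V_1,V_2$ and is positive at $(w,1)$. For $k=1,2$, complete it to a basis $(\mu,\mu_k)$ of the integer forms vanishing at $V_k$. The pair $V_k,W$ is part of a basis of $\ZZ^3$ if and only if $\mu(W)$ and $\mu_k(W)$ are coprime.

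Let $p$ be a large prime. Choose $W\in\ZZ^3$ with $\mu(W)=p$, at a distance from the ray through $(w,1)$ which is bounded independently of $p$. Adding $V_2$ to $W$ changes $\mu_1(W)$ by a fixed nonzero integer and changes neither $\mu(W)$ nor $\mu_2(W)$. The symmetric statement holds for $V_1$. So we can arrange that $p$ divides neither $\mu_1(W)$ nor $\mu_2(W)$. The point defined by $W$ tends to $w$ as $p\to\infty$.
\end{proof}

\section{Construction of the map $f_0$}\label{app:f0}

We build a vector field on $\TT^3=\RR^3/\ZZ^3$ whose last component, the time component, is positive. After normalizing that component to $1$, the flow from time $0$ to time $1$ defines $f_0$ and $F_0$.

\subsection{Vector field}
For each edge $e$ of $P$, complete the vectors $V_e,W_e$ of its endpoints to a basis $(V_e,C_e,W_e)$ of $\ZZ^3$. Let $(x_e,y_e,z_e)$ be the associated coordinates, with the sign chosen so that $y_e\leq0$ on $P\times\{1\}$. Put
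$$\mathcal C_e:=\{x_e\geq0,\ y_e\leq0,\ z_e\geq0\}.$$
Replace each $C_e$ by $C_e+L(V_e+W_e)$. As $L\to\infty$, the cones $\mathcal C_e$ increase and their interiors exhaust $\{y_e<0\}$. Also $C_{e'}/L\to V_{e'}+W_{e'}$, and this vector has $y_e<0$ when $e'\neq e$. So for $L$ large, each $C_e$ has positive time component, and
\begin{equation}\label{eq:cones}
 P\times\{1\}\subset\mathcal C_e,\qquad C_{e'}\in\operatorname{int}\mathcal C_e\quad\text{for }e'\neq e.
\end{equation}

Choose an origin for each coordinate system. Dropping the index $e$, let $\Omega_e\subset\TT^3$ be the union of two \emph{channels} and a \emph{column}:
$$
 \{\|y\|\leq\delta,\ \|z\|\leq\delta\}\ \cup\ \{\|y-\tfrac12\|\leq\delta,\ \|x\|\leq\delta\}\ \cup\ \{\|x\|\leq\delta,\ \|z\|\leq\delta\}.
$$
This is a neighborhood of three circles. For generic origins and small $\delta>0$, the sets $\Omega_e$ are pairwise disjoint.

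Let $a(y)\geq0$ be smooth and $\frac12$-periodic, vanishing exactly where $\dist(y,\frac12\ZZ)\leq\delta/3$. Let $b(y)\geq0$ be smooth and $1$-periodic, positive exactly where $\|y\|<\delta$. Put
$$Y_e:=b(y_e)V_e+a(y_e)C_e+b(y_e-\tfrac12)W_e.$$
Take cut-offs $\theta_e$ with disjoint supports, with $\theta_e=1$ near $\Omega_e$, and take a vector $Y_0\in P\times\{1\}$. Our field is
$$X:=\sum_e\theta_eY_e+\Bigl(1-\sum_e\theta_e\Bigr)Y_0.$$
By \eqref{eq:cones}, for each $e$ the components $x_e$ and $z_e$ of $X$ are nonnegative everywhere, and the component $y_e$ is nonpositive near the planes $\{y_e\in\frac12\ZZ\}$. So along trajectories in $\RR^3$:
\begin{equation}\label{eq:monotone}
 x_e\text{ and }z_e\text{ do not decrease, and }\ce{2y_e}\text{ does not increase.}
\end{equation}

\subsection{Proof of Proposition \ref{prop:f0}}
Fix $e$, and take $\delta/3<\delta'<\delta$ and $0<\rho<\delta$. The $V$-gate is the slice at time $0$ of $\{|y|\leq\delta',\,|z|\leq\rho\}$, with coordinates $s=y$ and $z$. In this channel $X=b(y)V+a(y)C$. So the return map is the time $1$ map of $\alpha(y)\partial_y$, where
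$$\alpha=\frac{q_Va}{q_Vb+q_Ca}$$
and $q_V,q_C$ are the time components of $V,C$. Let $\lambda^\pm$ be the $x$-coordinate of the point where the trajectory crosses $y=\pm\delta$. Then $\lambda^\pm\circ T=\lambda^\pm-1$ and $\partial_y\lambda^\pm=-q_C/q_V-b/a<0$. For $\delta'$ close to $\delta/3$ we have $\inf\lambda^+\geq\sup\lambda^-$.

The $W$-gate is defined in the same way in the other channel. These gates form a separated family. The label of a point is the value of $(x,\frac12\ce{2y},z)$ where its trajectory enters or leaves the channel. In the column, between the two channels, $X$ is a positive multiple of $C$. This gives (C1).

Now interpolate a chain by trajectories of $X$, and consider a complete passage through a gate of another edge $e'$, say its $V$-gate. Between entering and leaving the channel, the displacement is
$$k_1V_{e'}+2\delta\,C_{e'}+k_2W_{e'},\qquad k_1\geq0,\quad|k_2|\leq2\rho.$$
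For $\rho$ small it lies in $\mathcal C_e$, by \eqref{eq:cones}. So \eqref{eq:monotone} remains valid across such passages. A cycle trapped in a gate of $e'$ also has its class in $\mathcal C_e$. This proves (C2) and (C3) with $K=0$.

Finally, each gate contains periodic points, so the vertices of $P$ belong to $\Rot(F_0)$. An orbit cannot cross a gate without jumping. So a periodic orbit of $f_0$ is either trapped in a gate of $e$ or avoids both gates of $e$. In both cases its class has $y_e\leq0$. As this holds for every edge, \eqref{eq:Franks} gives $\Rot(F_0)=P$.\qed

\end{document}
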